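\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{thm*}{Theorem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Fbar}{\overline{\mathbb F}_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\m}{\mathfrak m}
\newcommand{\g}{\mathfrak g}
\newcommand{\M}{\mathfrak M}
\newcommand{\rhobar}{\overline\rho}
\newcommand{\Rbar}{\overline R}
\DeclareMathOperator{\GL}{GL}
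\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Nil}{Nil}
\DeclareMathOperator{\ini}{in}

\begin{document}

\title[Serre weights and restriction to inertia]{Serre weights of generic tame representations and restriction to inertia}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a $p$-adic field. The Serre weights of a mod $p$ representation of the absolute Galois group of $K$ are expected to depend only on its restriction to inertia. We prove the local form of this expectation for generic tame representations of any dimension, allowing $K$ to be ramified. The restriction to inertia determines the components of the Emerton-Gee stack through such a representation, and whether it has a potentially crystalline lift of a given regular Hodge type and inertial type. Genericity is the usual condition for $\GL_2$, imposed on each pair of characters. The proof cuts out the tame locus by $[K:\Q_p]n(n-1)/2$ equations, using connections with nilpotent $p$-curvature.
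\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a finite extension $K$ of $\Q_p$, with absolute Galois group $G_K$ and inertia group $I_K$, and let $\rhobar:G_K\to\GL_n(\Fbar)$ be continuous. There are two standard local ways to attach Serre weights to $\rhobar$. One records the Hodge types of the crystalline lifts of $\rhobar$, as in \cite{GHS}. The other records which irreducible components of the reduced Emerton-Gee stack $\cX_{n,\mathrm{red}}$ of \cite{EG} contain $\rhobar$.

Both definitions involve the whole of $G_K$. Serre's recipe and its explicit generalizations involve only $\rhobar|_{I_K}$, and Gee, Herzig and Savitt expect the set of Serre weights to depend only on this restriction in general \cite[\S 1.6]{GHS}. This is not formal, even when $\rhobar$ is a sum of characters. A crystalline lift of $\rhobar$ is usually irreducible, so there is no evident way to modify it when one summand of $\rhobar$ is twisted by an unramified character.

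For $n=2$ and $p>2$, the expectation is confirmed in \cite[\S 6]{GLS} through an explicit description of the weights. In arbitrary dimension, the information available comes from local models. When $K$ is unramified, the models of \cite[\S 7.4]{LLLM} show that the components labelled by sufficiently deep weights are stable under unramified twists of summands. The required depth grows linearly with $n$, which forces $p$ to be at least of the order of $n^2$. The methods of \cite{LLLMext}, which allow ramification, also need genericity that grows with $n$. Bhatt, Gee and Kisin \cite{BGK} give a condition on $\rhobar|_{I_K}$ that is necessary for a crystalline lift to exist, but a necessary condition does not transfer a lift from one representation to another.

We treat all components, all regular Hodge types and all inertial types at once, without computing the set of weights.

\subsection{Main result}
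Let $e$ be the ramification index of $K$. Suppose $\rhobar$ is tame, with $\rhobar|_{I_K}=\chi_1\oplus\dots\oplus\chi_n$. For $i\ne j$, write $\chi_i\chi_j^{-1}$ as a fundamental character of some niveau $t$ raised to the power $\sum_{k=0}^{t-1}a_kp^k$, with $0\le a_k\le p-1$. We call $\rhobar$ \emph{generic} if, for every such pair, the digits $a_k$ lie in $[e,p-1-e]$ and are neither all equal to $e$ nor all equal to $p-1-e$.

For $n=2$ and $e=1$ this is the condition of \cite[Def.~11.7]{BP}; compare \cite{DS} for ramified $K$. For a sum of characters of $G_{\Q_p}$, it says only that no ratio is trivial, cyclotomic or inverse cyclotomic on inertia. Generic representations exist as soon as $p>(e+1)n$, and their existence implies $p-1>en$.

\begin{thm*}[Theorem \ref{main}]
Let $n\geq2$ and $d=[K:\Q_p]n(n-1)/2$. Let $\rhobar,\rhobar':G_K\to\GL_n(\Fbar)$ be continuous, with $\rhobar$ tame and generic and $\rhobar'|_{I_K}\cong\rhobar|_{I_K}$. Let $\lambda$ be a regular Hodge type and $\tau$ any inertial type.
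\begin{enumerate}
\item The representations $\rhobar$ and $\rhobar'$ lie on the same irreducible components of $\cX_{n,\mathrm{red}}$.
\item The representation $\rhobar$ has a potentially crystalline (resp.\ potentially semistable) lift of type $(\lambda,\tau)$ if and only if $\rhobar'$ does.
\item Let $R^{\lambda,\tau}$ be the corresponding lifting ring of $\rhobar$. Each irreducible component of its special fiber contains the whole locus of tame lifts of $\rhobar$ in characteristic $p$. That locus is cut out of the component set-theoretically by $d$ equations, which are independent of $(\lambda,\tau)$.
\end{enumerate}
\end{thm*}

In particular, for generic tame $\rhobar$, the sets $\mathrm W^\exists_{\mathrm{cris}}(\rhobar)$ and $\mathrm W^\forall_{\mathrm{cris}}(\rhobar)$ of \cite{GHS} depend only on $\rhobar|_{I_K}$. We do not prove the expectation of \cite{GHS} in full: the theorem says nothing about non-generic or wildly ramified representations.

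\subsection{Outline of the article}
The components in (3) have dimension $n^2+d$, and the tame locus is irreducible of dimension $n^2$. By Krull's theorem, it is therefore enough to find $d$ functions whose common zeros on each component are tame.

In Section \ref{phi sec} we put the Frobenius matrix $A$ of the universal lift in a normal form, and we recall the mod $p$ differential equation coming from the monodromy operator. Section \ref{nil sec} studies a space of connections on $\mathbb P^1$ and shows that those with nilpotent $p$-curvature form a cone of dimension at most $d$. In Section \ref{eq sec} we show that, for lifts with small Hodge-Tate weights, the leading term of the logarithmic derivative of $A$ gives a nonzero point of this cone. A system of parameters for the cone then supplies the $d$ functions. Section \ref{EG sec} shows that lifts with small weights account for every component of $\cX_{n,\mathrm{red}}$.

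\subsection{Notation and conventions}
Let $k$ be the residue field of $K$, let $f=[k:\F_p]$, and fix a uniformizer $\pi$. We write $\varepsilon$ for the cyclotomic character, with Hodge-Tate weight $1$, and $\omega$ for its reduction. Our coefficients are the integers $\cO$ of a finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $\F$. We enlarge $\cO$ freely. The symbol $\cO'$ always denotes the integers of a further finite extension.

\subsubsection{Generic representations}
For $c\in\Z_{(p)}$, let $\omega_{[c]}:I_K\to\overline k^\times$ be the character $\gamma\mapsto\gamma(\pi^c)/\pi^c$. This identifies $\Z_{(p)}/\Z$ with the group of tame characters, and $\omega|_{I_K}=\omega_{[e/(p-1)]}$. Expanding $c$ in base $p$ shows that genericity is equivalent to
\begin{equation}\label{generic}
\chi_i\chi_j^{-1}\neq\iota\circ\omega_{[c]}\quad\text{for all } i\ne j,\ \ \iota:\overline k\xrightarrow{\sim}\Fbar,\ \ |c|\le \frac e{p-1}.
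\end{equation}

\begin{ass}
From now on $n\ge2$, and $\rhobar:G_K\to\GL_n(\F)$ is tame and generic, with $\rhobar|_{I_K}$ diagonal.
\end{ass}

By (\ref{generic}), the $\chi_i$ give $n$ points of $\mathbb R/\Z$ at mutual distances greater than $e/(p-1)$. Hence
\begin{equation}\label{plarge}
en<p-1.
\end{equation}

\subsubsection{Descent data}
Choose $m$ prime to $p$ and divisible by $p^f-1$ and by the order of $\rhobar(I_K)$. Let $L=K'(\pi_L)$, where $\pi_L^m=\pi$ and $K'/K$ is finite unramified. We take $K'$ so large that $L$ contains $\mu_{pm}$ and $\rhobar|_{G_L}$ is trivial. Let $l$ be the residue field of $L$, which we assume embeds in $\F$. Let $\Delta=\Gal(L/K)$, with inertia subgroup $\Delta_0\cong\mu_m$, and set
\[
h=em,\qquad \delta=\frac h{p-1},\qquad r=n-1 .
\]
Then $\delta$ is an integer, and (\ref{plarge}) gives $r\le p-2$ and $r\delta<h$.

Let $L_\infty$ be obtained from $L$ by adjoining a compatible system of $p$-power roots of $\pi_L$. The group $\Delta$ acts on the field of norms $l(\!(u)\!)$ of $L_\infty/L$, naturally on $l$ and by $\gamma(u)=(\gamma(\pi_L)/\pi_L)u$. We write $\partial=u\frac{d}{du}$. The Frobenius $\varphi$ sends $u$ to $u^p$ and is linear for the coefficients. In characteristic $p$ we have $\partial\circ\varphi=0$ and $\partial^p=\partial$. Tensor products with $l$ are over $\F_p$.

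\subsubsection{Lifting rings}
Let $R$ be the universal lifting ring of $\rhobar$ over $\cO$, and let $\Rbar=R/\varpi$, with maximal ideal $\m$. Let $\Rbar^{\mathrm t}$ be the quotient of $\Rbar$ classifying tame lifts. The tame inertia group has pro-order prime to $p$, so the tame quotient of $G_K$ has $H^2=0$ and $\dim H^1=\dim H^0$ with coefficients in $\ad\rhobar$. Thus $\Rbar^{\mathrm t}$ is a power series ring over $\F$ in $n^2$ variables.

\section{\'Etale $\varphi$-modules with descent}\label{phi sec}

In this section we describe two bases for the \'etale $\varphi$-module of a lift of $\rhobar$. The first exists universally and detects tameness. The second exists for lifts with small Hodge-Tate weights and carries a differential equation.

\subsection{A normal form}
For a lift $\rho$ of $\rhobar$ to a finite local $\F$-algebra $\Lambda$, let
\[
M(\rho)=\bigl(\rho\otimes_{\F_p}l(\!(u)\!)^{\mathrm{sep}}\bigr)^{G_{L_\infty}} .
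\]
By \cite{Fon}, this is an \'etale $\varphi$-module, free of rank $n$ over $(\Lambda\otimes l)(\!(u)\!)$, and it has a semilinear action of $\Delta$. In the standard basis of $M(\rhobar)$, the matrix of $\varphi$ is $1$ and $\Delta$ acts through $\rhobar$.

Let $\Delta$ act on matrices by $X\mapsto\rhobar(\gamma)\gamma(X)\rhobar(\gamma)^{-1}$, and put
\[
\g=M_n\bigl((\F\otimes l)(\!(u)\!)\bigr)^\Delta,\qquad \g_b=\bigl(M_n(\F\otimes l)u^b\bigr)^\Delta .
\]
Frobenius maps $\g_b$ bijectively onto $\g_{pb}$. Genericity takes the following form.

\begin{lemma}\label{gap}
A $\Delta_0$-invariant matrix has no terms of $u$-degree $b$ with $0<|b|\le\delta$, and its constant term is diagonal.
\end{lemma}

\begin{proof}
On the factor of $\F\otimes l$ indexed by $\iota:l\to\F$, the group $\Delta_0$ acts on the $(i,j)$ entry in degree $b$ by $\chi_i\chi_j^{-1}\cdot(\iota\circ\omega_{[b/m]})$. If $|b|\le\delta$, then $|b/m|\le e/(p-1)<1$. By (\ref{generic}), this character is then trivial only if $i=j$ and $b=0$.
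\end{proof}

The next lemma is the matrix version of the usual reduction of an Artin-Schreier equation. Normal forms of this kind, and the relation between their logarithmic derivatives and wild ramification, are studied in \cite{Abr}.

\begin{lemma}\label{normal form}
The $\varphi$-modules of the universal lift over the rings $\Rbar/\m^j$ have compatible bases in which $\Delta$ acts through $\rhobar$ and Frobenius has matrix
\[
A=1+A_0+\sum_{a>0,\ p\nmid a}A_{-a},\qquad A_{-a}\in\m\otimes_\F\g_{-a}\quad(a\geq0),
\]
where $A_{-a}\to0$ in the $\m$-adic topology.
\end{lemma}

\begin{proof}
By Galois descent, $M(\rho)$ is the base change of the projective $(\Lambda\otimes k)(\!(u^m)\!)$-module $M(\rho)^\Delta$. This module lifts $M(\rhobar)^\Delta$, so it is isomorphic to $\Lambda\otimes_\F M(\rhobar)^\Delta$, compatibly as $\Lambda$ runs through the $\Rbar/\m^j$. We obtain bases in which $\Delta$ acts through $\rhobar$. The Frobenius matrix $A$ is then $\Delta$-invariant and congruent to $1$ modulo $\m$.

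A change of basis by $1+y$, with $y\in\m^j\otimes\g$, adds $\varphi(y)-y$ to $A$ modulo $\m^{j+1}$. Now $\varphi-1$ is bijective on series with only positive powers of $u$, and $\g_{-pa}=\varphi(\g_{-a})$. Hence
\[
\g=(\varphi-1)\g+\g_0+\bigoplus_{a>0,\ p\nmid a}\g_{-a},
\]
and the lemma follows by successive approximation.
\end{proof}

We fix such an $A$, and let $I\subset\m$ be the ideal generated by the coordinates of the $A_{-a}$ with $a>0$.

\begin{lemma}\label{tame}
We have $\Spec\Rbar/I\subset\Spec\Rbar^{\mathrm t}$.
\end{lemma}

\begin{proof}
Let $\rho$ be the universal lift over $\Rbar/I$. Its Frobenius matrix is constant in $u$, so $\rho|_{G_{L_\infty}}$ is unramified. We show by induction that $\rho|_{I_L}$ is trivial modulo $\m^j$. Granting this for $j$, the reduction of $\rho-1$ modulo $\m^{j+1}$ is an $I_K$-equivariant homomorphism $z$ from $I_L$ to a sum of copies of $\ad\rhobar$. It cuts out an elementary abelian $p$-extension of $L^{\mathrm{ur}}$ inside $L^{\mathrm{ur}}L_\infty$.

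Put $\pi_i=\pi_L^{1/p^i}$ and $L_i=L^{\mathrm{ur}}(\pi_i)$. If $x\in L_0^\times$ becomes a $p$-th power in $L_{i+1}$, then Kummer theory gives $x\in\pi_i^aL_i^{\times p}$ for some $a$. When $i\ge1$, taking valuations shows that $p\mid a$, so $x$ is already a $p$-th power in $L_i$. Hence $z$ factors through $\Gal(L_1/L_0)$, on which $I_K$ acts by $\omega$. By (\ref{generic}) and (\ref{plarge}), $\omega|_{I_K}$ does not occur in $\ad\rhobar$. Therefore $z=0$.
\end{proof}

\subsection{Monodromy modulo $p$}
\begin{defn}
A lift $\rho:G_K\to\GL_n(\cO')$ of $\rhobar$ is \emph{small} if $\rho^\vee|_{G_L}$ is semistable with Hodge-Tate weights in $[0,r]$.
\end{defn}

Let $E=u^h+pU$ be the Eisenstein polynomial of $\pi_L$. Here $U\in W(k)[u^m]$ is a unit of $\mathfrak S=W(l)[\![u]\!]$. Let $w$ be the reduction of $u^h/U$ modulo $p$. It is $\Delta$-invariant and has valuation $h$.

The congruence below is a form of the monodromy condition of \cite{LLLM} and of the truncated monodromy of \cite[\S 2]{BLL}. We include a proof because we need it for semistable representations with descent data.

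\begin{prop}\label{monodromy}
Let $\rho$ be a small lift over $\cO'$, and let $\Lambda=\cO'/\varpi$. Then $M(\rho\otimes\Lambda)$ has a basis with the following properties.
\begin{enumerate}
\item Each $\gamma\in\Delta_0$ acts by a matrix $D_\gamma\in\GL_n(\Lambda\otimes l)$.
\item If $\Phi$ is the Frobenius matrix, then $\Phi$ and $u^{hr}\Phi^{-1}$ have entries in $(\Lambda\otimes l)[\![u]\!]$.
\item There is $Y\in M_n((\Lambda\otimes l)[\![u]\!])$ with $D_\gamma\gamma(Y)D_\gamma^{-1}=Y$ for all $\gamma\in\Delta_0$ and
\begin{equation}\label{Yeq}
w^{-1}Y\equiv(\Phi\varphi(Y)-\partial\Phi)\Phi^{-1}\pmod{u^hM_n((\Lambda\otimes l)[\![u]\!])}.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
By \cite{Kis06}, the \'etale $\varphi$-module of $\rho|_{G_{L_\infty}}$ contains a unique Breuil-Kisin lattice $\M$ of finite height, and its height is at most $r$. It is free over $\mathfrak S\otimes_{\Z_p}\cO'$, and it is $\Delta$-stable by uniqueness. As $\Delta_0$ has order prime to $p$, we can choose a basis $\beta$ on which $\Delta_0$ acts by constant matrices $D_\gamma$. Write $\varphi(\beta)=\beta\Phi$ and $\Psi=E^r\Phi^{-1}$. This gives (1) and (2). For the rest of the proof we omit the factor $\otimes_{\Z_p}\cO'$.

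Let $S$ be the $p$-adic completion of the divided power envelope of $W(l)[u]$ along $E$. Let $\mathcal M=S\otimes_{\varphi,\mathfrak S}\M$, with basis $\beta^*=1\otimes\beta$, so that $\varphi(\beta^*)=\beta^*\varphi(\Phi)$. Since $S=\mathfrak S+\Fil^pS$ and $\mathfrak S\cap\Fil^rS=E^r\mathfrak S$, its filtration is
\[
\Fil^r\mathcal M=\{\beta^*y:\Phi y\in(\Fil^rS)^n\}=\beta^*\Psi\mathfrak S^n+(\Fil^pS)\mathcal M .
\]
Because $r\le p-2$, Liu's theorem \cite[Thm.~2.3.5, \S\S 3.4--3.5]{Liu} says that $\mathcal M$ is strongly divisible. In particular, the negative of the monodromy operator is a derivation $\nabla:\mathcal M\to\mathcal M$ over $\partial$ such that $\nabla\varphi=p\varphi\nabla$ and $E\nabla(\Fil^r\mathcal M)\subset\Fil^r\mathcal M$. Write $\nabla\beta^*=\beta^*B$. The last condition gives
\begin{equation}\label{griffiths}
E(B\Psi+\partial\Psi)=\Psi C+Z,\qquad C\in M_n(\mathfrak S),\quad Z\in M_n(\Fil^pS).
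\end{equation}

Put $c=\varphi(E)/p\in S^\times$ and $C'=C-r\,\partial E$. Note that $\partial c=\varphi(\partial E)$. Applying $c\nabla\varphi=\varphi(E)\varphi\nabla$ to $\beta^*\Psi$ gives
\[
p^rc^r\bigl(cB+r\varphi(\partial E)\bigr)=p^rc^r\varphi(C)+\varphi(\Phi Z).
\]
As $\varphi(\Fil^pS)\subset p^{p-1}S$, we get $cB\equiv\varphi(C')$ modulo $p$. On the other hand, multiplying (\ref{griffiths}) on the left by $\Phi$ and differentiating $\Phi\Psi=E^r$ gives
\begin{equation}\label{griffiths2}
E(\Phi B-\partial\Phi)\Psi=E^rC'+\Phi Z .
\end{equation}

Now reduce to $S/(\varpi,\Fil^pS)=(\Lambda\otimes l)[u]/u^{ph}$, where $c=\varphi(U)$. Setting $Y=U^{-1}C'\bmod\varpi$, we have $B=\varphi(Y)$ in this ring. Dividing the reduction of (\ref{griffiths2}) by $u^{h(r+1)}$ gives (\ref{Yeq}) modulo $u^{h(p-r-1)}$, and hence modulo $u^h$.

Finally, $D_\gamma\gamma(\Phi)=\Phi\varphi(D_\gamma)$, so the map $Y\mapsto D_\gamma\gamma(Y)D_\gamma^{-1}$ preserves the set of solutions of (\ref{Yeq}). This set is an affine space, so we may average $Y$ over $\Delta_0$.
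\end{proof}

\section{Connections with nilpotent $p$-curvature}\label{nil sec}

We regard
\[
W=\bigoplus_{a=1}^h\g_{-a}
\]
as an affine space over $\F$. A point $P$ of $W$ defines a connection $\partial+P$. Its $p$-curvature
\[
\psi(P)=(\partial+P)^p-(\partial+P)
\]
is a matrix of polynomials in $u^{-1}$ of degree at most $ph$. Let $\Nil\subset W$ be the closed subscheme where $\psi(P)$ has characteristic polynomial $T^n$.

\begin{prop}\label{nil dim}
We have $\dim\Nil\le d$.
\end{prop}

We will degenerate the $p$-curvature to the $p$-th power of a Higgs field, as in \cite{LP}. This reduces the proposition to the following lemma, which is a variant of Laumon's dimension count for the global nilpotent cone \cite{Lau}. For an embedding $\iota:l\to\Fbar$, put
\[
W_\iota=\Bigl(\bigoplus_{a=1}^hM_n(\Fbar)u^{-a}\Bigr)^{\Delta_0},
\]
where $\Delta_0$ acts on $u$ through $\iota$.

\begin{lemma}\label{higgs}
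The nilpotent matrices in $W_\iota$ form a cone of dimension at most $en(n-1)/2$.
\end{lemma}

\begin{proof}
We work with $\Delta_0$-equivariant sheaves on $\mathbb P^1_{\Fbar}$, with coordinate $u$. For such a sheaf, let $\chi=\dim(H^0)^{\Delta_0}-\dim(H^1)^{\Delta_0}$. Let $V$ be the trivial bundle of rank $n$, with $\Delta_0$ acting through $\rhobar$, and set
\[
\cE=\mathcal End(V),\qquad\cL=\cO_{\mathbb P^1}(h[0]-[\infty]),\qquad\mathcal K=\cO_{\mathbb P^1}(-[0]-[\infty]).
\]
Then $W_\iota=H^0(\cE\otimes\cL)^{\Delta_0}$, and the invariant form $du/u$ identifies $\mathcal K$ with the canonical bundle.

A nilpotent $P\in W_\iota$ gives a $\Delta_0$-stable filtration of $V$ by the subbundles $V_i=\ker P^i$. Their degrees are bounded independently of $P$, because $V/V_i$ embeds in $V\otimes\cL^i$. Let $\mathcal Q$ be the scheme of pairs consisting of a $\Delta_0$-stable filtration by subbundles, with degrees in this range, and an element of $W_\iota$ that strictly lowers the filtration. This scheme is of finite type. It suffices to bound the dimension of its tangent space at each point of the form $((\ker P^i)_i,P)$.

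Let $\cP\subset\cE$ be the subbundle preserving the filtration and $\cU\subset\cP$ the subbundle lowering it. The tangent space is $H^0(\mathcal T)^{\Delta_0}$, where
\[
\mathcal T=\{(y,P')\in(\cE/\cP)\oplus(\cE\otimes\cL):P'\equiv[y,P]\bmod\cU\otimes\cL\}.
\]
This bundle is an extension of $\cE/\cP$ by $\cU\otimes\cL$.

At the generic point of $\mathbb P^1$, the centralizer of $P$ lies in $\cP$ and has dimension $\sum_i\rk(V_i/V_{i-1})^2=\rk\cP-\rk\cU$. So $y\mapsto[y,P]$ maps $\cP$ generically onto $\cU\otimes\cL$. It follows that the map $\cE\to\mathcal T$ given by $y\mapsto(y,[y,P])$ has torsion cokernel. Since $H^1(\cE)=0$, we get $H^1(\mathcal T)=0$.

The trace pairing identifies $\cU$ with the dual of $\cE/\cP$. By Serre duality, the tangent space therefore has dimension
\[
\chi(\cU\otimes\cL)-\chi(\cU\otimes\mathcal K)=\sum_{a=0}^h\dim(\cU_0\otimes u^{-a})^{\Delta_0},
\]
where $\cU_0$ is the fiber at $u=0$. The elements $u^{-1},\dots,u^{-h}$ afford each character of $\Delta_0$ exactly $e$ times, so the terms with $a>0$ sum to $e\rk\cU\le en(n-1)/2$. By Lemma \ref{gap}, an element of $\cU_0^{\Delta_0}$ is both diagonal and nilpotent, so the term with $a=0$ vanishes.
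\end{proof}

\begin{proof}[Proof of Proposition \ref{nil dim}]
Choose one $\iota$ above each of the $f$ embeddings of $k$. The projection $W\otimes\Fbar\to\bigoplus_\iota W_\iota$ is injective, since $\Delta$ acts transitively on the embeddings of $l$ above a given embedding of $k$. By Lemma \ref{higgs}, the cone of nilpotent matrices in $W$ has dimension at most $d$.

As a function of the coordinates of $P$, the matrix $\psi(P)$ has degree at most $p$, and its homogeneous part of degree $p$ is $P^p$. Hence the coefficient of $T^{n-i}$ in its characteristic polynomial has degree at most $pi$, and the part of degree $pi$ is the corresponding coefficient for $P^p$. So every point at infinity of the projective closure of $\Nil$ is represented by a $P$ with $P^p$ nilpotent. These points form a set of dimension at most $d-1$, and the proposition follows.
\end{proof}

Give the coordinates on $\g_{-a}$ weight $a$. Rescaling $u$ commutes with $\partial$, so $\Nil$ is defined by a weighted homogeneous ideal. Taking powers of a homogeneous system of parameters, and adding zeros if necessary, gives the following.

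\begin{cor}\label{sop}
There are weighted homogeneous polynomials $F_1,\dots,F_d$ on $W$, of a common weight $D_0>0$, whose only common zero in $\Nil(\Fbar)$ is the origin.
\end{cor}

\section{Equations for the tame locus}\label{eq sec}

We now combine the two previous sections. Let $\Omega\in\m\otimes_\F W$ be the sum of the terms of $-\partial A\cdot A^{-1}$ of degrees $-1,\dots,-h$, and set
\[
J=(F_1(\Omega),\dots,F_d(\Omega))\subset\m .
\]

\begin{prop}\label{equations}
Let $R'$ be an $\cO$-flat quotient of $R$ such that every $\cO$-algebra map $R'\to\cO'$ gives a small lift. Then $I$ maps into the radical of $J$ in $R'/\varpi$.
\end{prop}

The proof rests on an estimate at each small lift, which we establish first.

\subsection{Leading terms}
Fix a small lift $\rho$ over $\cO'$, and write
\[
\Lambda=\cO'/\varpi\cong\F'[s]/s^N .
\]
In this subsection, $A$ and $\Omega$ denote their specializations along $\Rbar\to\Lambda$. We assume that $I\Lambda\ne0$. Let $\theta>0$ be the largest value of $a/j$ over the monomials $s^ju^{-a}$ occurring in $A-1$. Here $j\ge1$, because $A\equiv1$ modulo $s$.

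For a matrix $X=\sum X_{j,b}s^ju^b$ over $(\Lambda\otimes l)(\!(u)\!)$, define
\[
\nu(X)=\min_{X_{j,b}\ne0}(b+\theta j),\qquad\nu'(X)=\min_{X_{j,b}\ne0}(b+\theta j/p).
\]
We call $b+\theta j$ the weight of $s^ju^b$. Both functions are superadditive on products, and neither decreases under $\partial$. Moreover,
\begin{equation}\label{nu}
\nu\ge\nu',\qquad\nu(\varphi(X))=p\,\nu'(X).
\end{equation}
By the choice of $\theta$, both $A$ and $A^{-1}=\sum_i(1-A)^i$ have $\nu\ge0$.

Let
\[
\mathcal A=(\F'\otimes l)[u^{-1}]/(u^{-a}:a\ge\theta N).
\]
When $\nu(X)\ge0$, its \emph{leading term} is $\ini(X)=\sum_{b+\theta j=0}X_{j,b}u^b$, viewed as a matrix over $\mathcal A$. This is a ring homomorphism, it commutes with $\partial$, and it kills the matrices with $\nu>0$. We put $\xi=\ini(A)$. Then $\xi-1$ is nonzero and involves only powers $u^{-a}$ with $a>0$ and $p\nmid a$.

Take $\Phi$ and $Y$ as in Proposition \ref{monodromy}. Let $g$ be the change of basis to the basis of Lemma \ref{normal form}, so that $A=g^{-1}\Phi\varphi(g)$. We bound $g$ by comparing valuations on the two sides of this equation. For the $u$-adic valuation this is a standard argument; see for example \cite[\S 4.2]{GKKSW}.

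\begin{lemma}\label{g bound}
We have $\nu'(g)\ge-r\delta$ and $\nu'(g^{-1})\ge0$.
\end{lemma}

\begin{proof}
From $\varphi(g)=\Phi^{-1}gA$ and (\ref{nu}), we get $p\nu'(g)\ge-hr+\nu'(g)$. From $\varphi(g^{-1})=A^{-1}g^{-1}\Phi$, we get $p\nu'(g^{-1})\ge\nu'(g^{-1})$.
\end{proof}

Now set
\[
X=g^{-1}Yg+w\,g^{-1}\partial g .
\]
Since $D_\gamma\gamma(g)=g\rhobar(\gamma)$, the matrix $X$ is $\Delta_0$-invariant in the sense of Lemma \ref{gap}. Because $h-r\delta>0$, Lemma \ref{g bound} gives
\begin{equation}\label{phiX}
\nu\bigl(\varphi(X)-\varphi(g^{-1}Yg)\bigr)\ge p(h-r\delta)>0 .
\end{equation}
Conjugate (\ref{Yeq}) by $g$. Its error term then has $\nu\ge h-r\delta>0$. Using (\ref{phiX}) and the identity $\partial A\cdot A^{-1}=g^{-1}(\partial\Phi\cdot\Phi^{-1})g-g^{-1}\partial g$, we obtain
\begin{equation}\label{Xeq}
w^{-1}X=A\varphi(X)A^{-1}-\partial A\cdot A^{-1}+(\text{a matrix with }\nu>0).
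\end{equation}

Write $X=\sum_jX_js^j$, and let $b_j$ be the $u$-adic valuation of $X_j$. The smallest weights among the terms involving $s^j$ are
\begin{equation}\label{weights}
b_j-h+\theta j\ \text{ in }w^{-1}X,\qquad pb_j+\theta j\ \text{ in }\varphi(X).
\end{equation}
These two numbers agree exactly when $b_j=-\delta$.

\begin{lemma}\label{X bound}
We have $\nu(w^{-1}X)\ge0$ and $\nu(\varphi(X))\ge0$.
\end{lemma}

\begin{proof}
Conjugation by $A$ preserves $\nu$. So if either number is negative, (\ref{Xeq}) shows that both equal some $\mu<0$. Let $j$ be the least exponent of $s$ in a term of weight $\mu$ of $\varphi(X)$. Since $A\equiv1$ modulo $s$, this term occurs unchanged in $A\varphi(X)A^{-1}$, and hence in $w^{-1}X$. Both numbers in (\ref{weights}) therefore equal $\mu$, so $b_j=-\delta$. This contradicts Lemma \ref{gap}.
\end{proof}

\begin{lemma}\label{leading}
If $\theta N>nph$, then $\ini(\Omega)$ is a nonzero point of $\Nil(\F')$.
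\end{lemma}

\begin{proof}
By Lemma \ref{X bound} we may define $P=\ini(w^{-1}X)$ and $H=\ini(\varphi(X))$. Then (\ref{Xeq}) gives
\begin{equation}\label{Peq}
P=\xi H\xi^{-1}-\partial\xi\cdot\xi^{-1}.
\end{equation}

We first locate the degrees of $H$ and $P$ using (\ref{weights}). If $X_j$ contributes to $H$, then $pb_j+\theta j=0\le b_j-h+\theta j$, so $b_j\le-\delta$. Thus $H$ involves only degrees that are divisible by $p$ and at most $-p\delta<-h$. If $X_j$ contributes to $P$, then in the same way $b_j\ge-\delta$, and Lemma \ref{gap} improves this to $b_j\ge0$. Thus $P$ involves only degrees at least $-h$. By (\ref{Peq}), $P$ is the part of $-\partial\xi\cdot\xi^{-1}$ in degrees $-1,\dots,-h$. In other words, $P=\ini(\Omega)$.

Next, $P\ne0$. Otherwise $\partial\xi\cdot\xi^{-1}=\xi H\xi^{-1}$. The left side is nonzero, and its first term, as a series in $u^{-1}$, has exponent prime to $p$. The first term of the right side is that of $H$, whose exponent is divisible by $p$.

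Finally, we compute the $p$-curvature. By (\ref{phiX}), $H=\ini(\varphi(g^{-1}Yg))$. So the coefficients of the characteristic polynomial of $H$ are the leading terms of those of $\varphi(Y)$. The latter lie in $(\Lambda\otimes l)[\![u]\!]$, so their leading terms are constants. As $H$ has no constant term, its characteristic polynomial is $T^n$. In particular $H^p=0$.

Equation (\ref{Peq}) says that $\partial+P=\xi\circ(\partial+H)\circ\xi^{-1}$ as operators on $\mathcal A^n$. Since $H$ commutes with $\partial$,
\[
\psi(P)=\xi(H^p-H)\xi^{-1}=-\xi H\xi^{-1}\quad\text{over }\mathcal A .
\]
Hence $\psi(P)$ has characteristic polynomial $T^n$ over $\mathcal A$. Before truncation, the coefficients of this polynomial have degree at most $nph<\theta N$ in $u^{-1}$. The characteristic polynomial is therefore $T^n$ already over $(\F'\otimes l)[u^{-1}]$.
\end{proof}

\subsection{From points to ideals}
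Let $M_0=\max(D_0,nph)$. This integer does not depend on the lift.

\begin{lemma}\label{pointwise}
For every small lift over $\cO'$, with $\Lambda=\cO'/\varpi$, we have $I^{M_0}\Lambda\subset J\Lambda$.
\end{lemma}

\begin{proof}
We may assume that $I\Lambda=(s^{j})$ with $M_0j<N$, since otherwise $I^{M_0}\Lambda=0$. Then $\theta\ge1/j$, so $\theta N>M_0$. By Lemma \ref{leading} and Corollary \ref{sop}, we have $F_i(\ini\Omega)\ne0$ for some $i$.

The coordinates of $\Omega$ in $\g_{-a}$ have $s$-adic order at least $a/\theta$, and their coefficients of $s^{a/\theta}$ are the coordinates of $\ini(\Omega)$. By weighted homogeneity, $D_0/\theta$ is an integer and
\[
F_i(\Omega)=F_i(\ini\Omega)\,s^{D_0/\theta}+(\text{higher powers of }s).
\]
As $D_0/\theta\le M_0j$, the ideal $J\Lambda$ contains $s^{M_0j}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{equations}]
Let $I',J'\subset R'$ be the preimages of the ideals generated by $I,J$ in $R'/\varpi$. Suppose that some $y\in I'$ is not in the radical of $J'$. Choose a prime of coheight one that contains $J'$ but not $y$, and normalize the quotient. This gives a local map $R'\to\F''[\![t]\!]$, with $\F''$ finite, which kills $J'$ but not $y$.

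Let $R''\subset R'[1/y]$ be the $R'$-subalgebra generated by $J'/y^{M_0+1}$. It is Noetherian and $\cO$-flat. Our map extends to $R''$ by sending the new generators to zero. The completion of $R''$ at the preimage of $(t)$ is an $\cO$-flat complete local Noetherian ring with finite residue field, so it has a local $\cO$-algebra map to some $\cO'$.

At this point of $R'$ we have $\varpi\in J'\cO'\subset y^{M_0+1}\cO'$, so $y$ maps to a nonzero element of the maximal ideal of $\cO'$. But Lemma \ref{pointwise} gives $y^{M_0}\in J'\cO'\subset y^{M_0+1}\cO'$, a contradiction.
\end{proof}

\section{Components of the Emerton-Gee stack}\label{EG sec}

Proposition \ref{equations} concerns only small lifts. We reach all regular Hodge types by passing through $\cX_{n,\mathrm{red}}$.

\subsection{Recollections}
We use the following facts from \cite[\S\S 3.6, 4.8, 5.5, 6.5, 8.3]{EG} and \cite{Kis08}. In (b) and (c), $\lambda$ is a regular Hodge type, and one may read either ``potentially crystalline'' or ``potentially semistable'' throughout.

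\begin{enumerate}
\item[(a)] The stack $\cX_{n,\mathrm{red}}$ is algebraic of finite type and equidimensional of dimension $d$. Its $\Fbar$-points are the representations $G_K\to\GL_n(\Fbar)$.

\item[(b)] The representations having a lift of type $(\lambda,\tau)$ are the $\Fbar$-points of a closed algebraic substack $\overline\cX{}^{\lambda,\tau}$ of $\cX_n$. Its underlying reduced stack is a union of components of $\cX_{n,\mathrm{red}}$.

\item[(c)] The morphism $\Spf R\to\cX_n$ is versal, and it pulls $\overline\cX{}^{\lambda,\tau}$ back to $\Spf R^{\lambda,\tau}/\varpi$. Here $R^{\lambda,\tau}$ is $\cO$-flat, and its $\cO'$-points are the lifts of type $(\lambda,\tau)$. A component $\cC$ containing $\rhobar$ pulls back to $\Spf R_\cC$, where $R_\cC$ is a quotient of $\Rbar$ that is equidimensional of dimension $n^2+d$.

\item[(d)] Each component has a dense open substack whose points are upper triangular, with diagonal characters $\eta_1,\dots,\eta_n$ whose restrictions to $I_K$ are fixed. There is a subset $\Sigma\subset\{1,\dots,n-1\}$ such that, for $i\in\Sigma$, we have $\eta_i\eta_{i+1}^{-1}=\omega$ and the extension of $\eta_{i+1}$ by $\eta_i$ is tr\`es ramifi\'ee. The map recording the $\eta_i$ is dominant onto the family of unramified twists satisfying these relations.
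\end{enumerate}

\subsection{Components through $\rhobar$}
\begin{prop}\label{contains tame}
Let $\cC$ be a component of $\cX_{n,\mathrm{red}}$ containing $\rhobar$, and let $Z$ be an irreducible component of $\Spec R_\cC$. Then $Z\cap V(J)=\Spec\Rbar^{\mathrm t}$ as sets.
\end{prop}

For the proof we need to place $\cC$ in a locus with small weights. The next lemma does this by constructing ordinary lifts, in the manner of \cite[\S 2]{GHLS}. Let $\lambda_0$ be the Hodge type with weights $0,-1,\dots,1-n$ at every embedding.

\begin{lemma}\label{cover}
Every component $\cC$ of $\cX_{n,\mathrm{red}}$ lies in a potentially semistable locus $\overline\cX{}^{\lambda_0,\tau}$ with $\tau$ trivial on $I_L$.
\end{lemma}

\begin{proof}
The order of $\omega|_{I_K}$ is at least $(p-1)/e>n$. By (d), $\cC$ therefore has a dense set of upper triangular points $\overline\sigma$ with the following property: for $i<j$, the equality $\eta_i\eta_j^{-1}=\omega$ holds only if $j=i+1$ and $i\in\Sigma$. Fix such a $\overline\sigma$, and enlarge $\cO$ so that it is defined over $\F$.

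Let $\mathfrak u\subset\mathfrak b$ be the strictly upper triangular and the upper triangular matrices in $\ad\overline\sigma$, and let $\mathfrak t=\mathfrak b/\mathfrak u$. Local duality gives $H^2(G_K,[\mathfrak u,\mathfrak u])=0$, and so
\[
H^2(G_K,\mathfrak u)=\bigoplus_{i\in\Sigma}H^2(G_K,\omega).
\]
The $i$-th coordinate of the connecting map $H^1(G_K,\mathfrak t)\to H^2(G_K,\mathfrak u)$ sends $(z_1,\dots,z_n)$ to $\pm(z_i-z_{i+1})\cup c_i$, where $c_i$ is the class of the extension of $\eta_{i+1}$ by $\eta_i$. A tr\`es ramifi\'ee class pairs nontrivially with the unramified line in $H^1(G_K,\F)$. So the unramified classes in $H^1(G_K,\mathfrak t)$ surject onto $H^2(G_K,\mathfrak u)$.

We now lift $\overline\sigma$ modulo successive powers of $\varpi$ to an upper triangular representation whose $i$-th diagonal character is an unramified twist of $\varepsilon^{1-i}[\eta_i\omega^{i-1}]$. Here $[\,\cdot\,]$ denotes the Teichm\"uller lift. At each step, once the diagonal has been lifted, the obstruction lies in $H^2(G_K,\mathfrak u)$. Changing the lift of the diagonal by an unramified class changes the obstruction by the image of that class under the connecting map. Hence the obstruction can be made to vanish.

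On $I_L$, the resulting lift has diagonal characters $1,\varepsilon^{-1},\dots,\varepsilon^{1-n}$. Its restriction to $G_L$ is thus ordinary, and so semistable \cite[Lem.~3.1.4]{GG}. It has Hodge type $\lambda_0$ and inertial type $\tau=\bigoplus_i[\eta_i\omega^{i-1}]|_{I_K}$, which is independent of $\overline\sigma$. The closed substack $\overline\cX{}^{\lambda_0,\tau}$ contains a dense set of points of the reduced stack $\cC$, and hence contains $\cC$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{contains tame}]
By Lemma \ref{cover} and (c), $R_\cC$ is a quotient of $R^{\lambda_0,\tau}/\varpi$, and every $\cO'$-point of $R^{\lambda_0,\tau}$ is small. Proposition \ref{equations} and Lemma \ref{tame} give inclusions of sets
\[
Z\cap V(J)\subset V(I)\subset\Spec\Rbar^{\mathrm t}.
\]
The ideal $J\subset\m$ has $d$ generators and $\dim Z=n^2+d$. By Krull's theorem, $\dim(Z\cap V(J))\ge n^2$. Since $\Spec\Rbar^{\mathrm t}$ is irreducible of dimension $n^2$, both inclusions are equalities.
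\end{proof}

\begin{cor}\label{twists}
If a component $\cC$ contains $\rhobar$, then it contains every $\rhobar'$ with $\rhobar'|_{I_K}\cong\rhobar|_{I_K}$.
\end{cor}

\begin{proof}
The characters $\chi_i$ are distinct, so Frobenius permutes their eigenlines. Its orbits give a decomposition $\rhobar=\rhobar_1\oplus\dots\oplus\rhobar_t$. The summand attached to an orbit of length $a$ is determined by the orbit together with the scalar by which the $a$-th power of a fixed Frobenius element acts on it. Hence $\rhobar'\cong\bigoplus_j\rhobar_j\otimes\mathrm{ur}_{z_j}$ for some $z_j\in\Fbar^\times$.

Twisting each $\rhobar_j$ by the universal unramified character gives a morphism $\mathbb G_{m,\F}^t\to\cX_n$ whose image contains $\rhobar'$. Its formal completion at the identity is a tame deformation of $\rhobar$. By Proposition \ref{contains tame}, the reduced ring $\Rbar^{\mathrm t}$ is a quotient of $R_\cC$. So the preimage of $\cC$ is a closed subscheme of $\mathbb G_{m,\F}^t$ that contains the formal neighbourhood of the identity. It is therefore the whole torus.
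\end{proof}

\section{Conclusion}

\begin{thm}\label{main}
Let $n\geq2$ and $d=[K:\Q_p]n(n-1)/2$. Let $\rhobar,\rhobar':G_K\to\GL_n(\Fbar)$ be continuous, with $\rhobar$ tame and generic and $\rhobar'|_{I_K}\cong\rhobar|_{I_K}$. Let $\lambda$ be a regular Hodge type and $\tau$ any inertial type.
\begin{enumerate}
\item The representations $\rhobar$ and $\rhobar'$ lie on the same irreducible components of $\cX_{n,\mathrm{red}}$.
\item The representation $\rhobar$ has a potentially crystalline (resp.\ potentially semistable) lift of type $(\lambda,\tau)$ if and only if $\rhobar'$ does.
\item Each irreducible component of $\Spec R^{\lambda,\tau}/\varpi$ contains $\Spec\Rbar^{\mathrm t}$. This locus is cut out of the component set-theoretically by the $d$ equations $F_1(\Omega),\dots,F_d(\Omega)$.
\end{enumerate}
\end{thm}

\begin{proof}
The representation $\rhobar'$ is also tame and generic, so (1) follows by applying Corollary \ref{twists} to both representations. Part (2) follows from (1) and (b). By (b) and (c), the space $\Spec R^{\lambda,\tau}/\varpi$ is a union of sets of the form $\Spec R_\cC$, so (3) follows from Proposition \ref{contains tame}.
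\end{proof}

\begin{remark}
Suppose the Serre weights of $\rhobar$ are defined by the condition $\rhobar\in\mathcal Z_\sigma$, where the $\mathcal Z_\sigma$ are effective sums of components of $\cX_{n,\mathrm{red}}$, as in the geometric Breuil-M\'ezard conjecture. By part (1), for generic tame $\rhobar$ this set of weights depends only on $\rhobar|_{I_K}$, whatever the cycles turn out to be. For $n=3$ and $p\ge5$, such cycles are constructed in \cite{BLL} for every $K$, and are shown there to compute the automorphic Serre weights under Taylor-Wiles hypotheses.
\end{remark}

\begin{remark}
For part (1), the range $|c|\le e/(p-1)$ in (\ref{generic}) cannot be replaced by $|c|<e/(p-1)$. Suppose $2e<p-1$. Then $\omega\oplus1$ satisfies the weaker condition, and it lies on the component whose general point is an unramified twist of a tr\`es ramifi\'ee extension of $1$ by $\omega$. By semicontinuity, $H^2(G_K,\ad)$ is nonzero at every point of that component. It vanishes for $\omega\,\mathrm{ur}_z\oplus1$ when $z\ne1$, so this representation does not lie on the component.
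\end{remark}

\end{document}
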